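# Random graphs of fixed genus converge to the Brownian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge1$, we show that a uniformly random connected labelled graph of genus $g$ with $n$ vertices, with distances divided by a constant times $n^{1/4}$, converges to the Brownian surface of genus $g$. The constant does not depend on $g$. The face-width, divided by $n^{1/4}$, converges to a multiple of the systole of this surface.

The proof has three steps. First, quadrangulations of genus $g$ with different weights on their two colour classes converge to the Brownian surface. Second, first-passage distances on their 3-connected core are asymptotically proportional to the distance in the quadrangulation. Third, for suitable weights this core differs from the core of the random graph only through its size, and a Tauberian argument transfers the limit.

## 1. Introduction

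Large random maps are now well understood as metric spaces. Le Gall [LG13] and Miermont [M13] proved that uniform planar quadrangulations converge to the Brownian sphere. Bettinelli and Miermont [BM] proved that uniform bipartite quadrangulations of genus $g$ converge to a random space $\mathbf S_g$, the Brownian surface of genus $g$.

Random graphs, which come without an embedding, are harder to handle. Albenque, Fusy and Lehéricy [AFL] and, independently, Stufler [S1] showed that random cubic planar graphs converge to the Brownian sphere. We know of no scaling limit for a family of graphs of positive genus. Our main result gives one, with no restriction on the degrees.

**Theorem 1.** *Let $g\ge1$, and let $G_n$ be uniform among the connected graphs of genus $g$ on $\{1,\dots,n\}$. Let $d_{\rm gr}$ be its graph distance and $\mu_{G_n}$ the uniform measure on its vertices. There is a constant $c_1>0$, independent of $g$, such that*
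$$\Big(V(G_n),\frac{d_{\rm gr}}{c_1n^{1/4}},\mu_{G_n}\Big)\xrightarrow[n\to\infty]{(d)}\mathbf S_g$$
*for the Gromov–Hausdorff–Prokhorov topology.*

The proof also shows how far $G_n$ is from being planar. The *systole* of a metric surface is the infimum of the lengths of its non-contractible loops.

**Theorem 2.** *There is a constant $c_2>0$ such that, jointly with Theorem 1, the face-width of $G_n$ divided by $c_2n^{1/4}$ converges in distribution to the systole of $\mathbf S_g$, which is almost surely positive and finite.*

Let us place these results in the literature. Planar graphs were enumerated asymptotically by Giménez and Noy [GN]. Graphs of fixed genus were enumerated by Chapuy, Fusy, Giménez, Mohar and Noy [CFGMN] and by Bender and Gao [BG]. These works show that the face-width tends to infinity, but do not give its order. The diameter of random planar graphs is $n^{1/4+o(1)}$ [CFGN]. First-passage percolation was studied on planar triangulations by Curien and Le Gall [CLG], and on uniform planar quadrangulations and maps by Lehéricy [Leh]. Non-bijective proofs of scaling limits for planar maps were recently given by Stufler [S2].

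We consider orientable surfaces with $g\geq1$ throughout. The core is then singled out as the only non-planar 3-connected component.

### General strategy of the proof and organization of the paper

**Decomposition along the 3-connected core.** As in [AFL], the graph is a 3-connected map with random edge lengths and small planar graphs attached. Without the cubic constraint, this map carries a weight per vertex and a weight per edge. In Section 3 we recall that the same weighted map is the core of a quadrangulation whose black and white vertices have *different* weights.

**Bicoloured quadrangulations.** Section 4 treats these quadrangulations. They are denoted by $Q_n$ and defined in Section 4.1.

**Theorem 3.** *For all critical weights and all $g\ge1$, the space $(V(Q_n),n^{-1/4}d)$, with the uniform measure on black vertices, on white vertices or on faces, converges to a multiple of $\mathbf S_g$. The multiple does not depend on $g$, and the three measures are asymptotically equal.*

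We use Chapuy's vertex gluing [C10, C11] to obtain $Q_n$ from a planar quadrangulation by cutting and regluing along geodesics. Gluing along geodesics is also the basis of [BM].

**Modification of distances.** Section 5 compares first-passage distances with $d$. The subadditive argument in a lower half-plane comes from [CLG]. We run it on the labelled tree rather than on a skeleton decomposition, which makes it insensitive to the weights. A bound on the systole then carries the result to genus $g$.

**From quadrangulations to graphs.** The two models give different laws to the size of the core. In Section 6 we remove this difference by deconvolution. In Section 7 we project the mass of $G_n$ on its core, following [AW, AFL], and obtain the following joint convergence.

**Theorem 4.** *Let $K_n$ be the core of $G_n$ and $d_R$ its radial distance. With the uniform measures on vertices, the three spaces*
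$$\Big(V(G_n),\frac{d_{\rm gr}}{c_1n^{1/4}}\Big),\qquad\Big(V(K_n),\frac{d_{\rm gr}}{c_1n^{1/4}}\Big),\qquad\Big(V(K_n),\frac{d_R}{2c_2n^{1/4}}\Big)$$
*converge jointly to the same copy of $\mathbf S_g$. In the second space, $d_{\rm gr}$ is the distance in $G_n$.*

## 2. Preliminaries

### 2.1 Definitions on graphs and maps

Graphs are simple, and their genus is their minimal orientable genus. Maps are drawn on oriented closed surfaces. A map $K$ has $v(K)$ vertices, $e(K)$ edges and $f(K)$ faces.

A quadrangulation $Q$ always comes properly coloured in black and white, with $n_\bullet$ black and $n_\circ$ white vertices. We write $d$ for its graph distance and $\operatorname{sys}(Q)$ for the length of its shortest non-contractible cycle.

The *radial quadrangulation* $R(K)$ has the vertices of $K$ as black vertices, the faces of $K$ as white vertices, and one edge per corner. Its faces correspond to the edges of $K$, and its distance is denoted by $d_R$. The *face-width* of $K$ is $\operatorname{sys}(R(K))/2$. The face-width of a graph of genus $g$ is the maximum over its embeddings of genus $g$.

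An event holds *a.a.s.* if its probability tends to 1. It holds *with very high probability* if its complement has probability $O(n^{-A})$ for every $A$. The letters $c,C$ denote positive constants that may change from line to line.

### 2.2 Gromov–Hausdorff–Prokhorov topology and Brownian surfaces

Take a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces, with distances multiplied by $(9/8n)^{1/4}$ and the uniform measure on vertices. It converges to $\mathbf S_g$ for the Gromov–Hausdorff–Prokhorov (GHP) topology [BM]. This space is almost surely homeomorphic to the surface of genus $g$ [Be, LGP].

We compare measures with the bounded Lipschitz norm $\|\cdot\|$, which metrizes the same convergence as the Prokhorov distance. Suppose that $O(n)$ points $x_i$ lie in a space covered by $M$ balls of radius $\varepsilon$, and that the $\zeta_i$ are i.i.d. and integrable. The law of large numbers in each ball gives, uniformly for fixed $M$,
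$$\Big\|\sum_i(\zeta_i-\mathbb E\zeta_i)\delta_{x_i}\Big\|\le C\varepsilon n\quad\text{a.a.s.}\tag{2.1}$$

The next lemma is deterministic. We apply it to random sequences through Skorokhod's representation.

**Lemma 5.** *Let $Q_n$ be quadrangulations of genus $g\ge 0$ and let $\varepsilon_n\to0$. Suppose that $(V(Q_n),\varepsilon_nd)$ converges in the Gromov–Hausdorff sense to a space $X$ homeomorphic to the surface of genus $g$. Measure lengths with $\varepsilon_nd$.*

*(i) For every $\theta>0$ there is $\theta'>0$ such that, for $n$ large, no vertex set of diameter at most $\theta'$ separates two vertices lying at distance at least $\theta$ from it.*

*(ii) If $g\ge1$, then $\varepsilon_n\operatorname{sys}(Q_n)\to\operatorname{sys}(X)\in(0,\infty)$. Moreover, the largest diameter of a disc bounded by a simple 4-cycle tends to $0$.*

*Proof.* (i) Otherwise, along a subsequence, the sets converge to a point $x$ and the two vertices converge to points other than $x$. These points are joined by a path in $X\setminus\{x\}$. A path of $Q_n$ that follows it avoids the set, a contradiction.

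(ii) The space $X$ is geodesic, and there is $r>0$ such that its loops of diameter less than $r$ are contractible. Send each vertex of $Q_n$ to a nearby point of $X$ and each edge to a geodesic. For $n$ large this extends over the faces to a continuous map.

Every loop of $X$ is homotopic to the image of a closed walk. Indeed, subdivide it into arcs of diameter much smaller than $r$, and join vertices near the subdivision points by geodesics. The map is therefore onto on fundamental groups. It is an isomorphism because surface groups are Hopfian.

The same subdivision turns a loop of length $l$ into a closed walk of length at most $l+o(1)$ in the corresponding class, and conversely. This proves the convergence of the systole. Closed walks of diameter less than $r/2$ are also contractible.

Finally, the outside of a disc contains a non-contractible cycle. If the disc is bounded by a 4-cycle, the outside thus has a vertex at distance at least $r/5$ from that cycle. By (i), all inside vertices are at distance $o(1)$ from the cycle. ∎

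## 3. The 3-connected core of graphs and quadrangulations

### 3.1 Decomposition of graphs

Put $\tau=5g/2-7/2$. We use the following two results of [GN, CFGMN, BG].

- For $g\ge0$, the number of connected labelled graphs of genus $g$ on $n$ vertices is asymptotic to $C_gn^{\tau}\rho^{-n}n!$, where $\rho$ does not depend on $g$.
- For $g\ge1$, the face-width of $G_n$ tends to infinity in probability.

A *core* is a map of genus $g\geq 1$ with a 3-connected underlying graph and face-width at least $2g+3$. In its radial quadrangulation there is no 2-cycle, and every 4-cycle bounds a face.

A *network* is a connected graph with two ordered unlabelled poles, which is a single edge or a 2-connected planar graph once the poles are joined. It is *decorated* by attaching a rooted connected planar graph at each non-pole vertex.

We use the results of Robertson and Vitray [RV]; see also [MT, Ch. 5] and [CFGMN]. The connected graphs of genus $g$ with face-width at least $2g+3$ are exactly those obtained from a core $K$ as follows: replace each edge by a decorated network, and attach a rooted connected planar graph at each vertex. The core is unique up to reflection and has the same face-width as the graph.

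Give weight $\rho^j/j!$ to an object with $j$ labelled vertices. Let $x$ be the total weight of rooted connected planar graphs, and $y$ that of decorated networks. By [GN, BGW], both are finite and $(x,y)$ lies on the singular curve of 3-connected planar maps. This means that, for some $r,s>0$,
$$xy=\frac r{(1+s)^2},\qquad y=\frac s{(1+r)^2},\qquad(1+r)(1+s)=4rs.\tag{3.1}$$
(In the notation of [GN], $r=1/(3t_0)$.)

Normalizing these weights defines *Boltzmann* rooted graphs and decorated networks. Let $G(K)$ be obtained from $K$ by substituting independent Boltzmann objects, and put
$$m(K)=x^{v(K)}y^{e(K)}/|\operatorname{Aut}K|.$$
Then, up to $o(1)$ in total variation,
$$\mathbb P(G_n\in\cdot)=\frac1{2C_gn^{\tau}}\sum_Km(K)\,\mathbb P\big(G(K)\in\cdot\,,\ |V(G(K))|=n\big).\tag{3.2}$$

**Lemma 6.** *Let $\xi$ and $\eta$ be the numbers of labelled vertices of a Boltzmann rooted graph and of a Boltzmann decorated network. Then $\mathbb P(\xi=j)\sim Cj^{-5/2}$ and $\mathbb P(\eta=j)=O(j^{-5/2})$. Both objects have diameter larger than $t$ with probability $O(t^{-5})$.*

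*Proof.* The first estimate is the planar enumeration. Joining the poles of a decorated network gives a connected planar graph on $j+2$ vertices in which two given vertices are adjacent. A fraction $O(1/j)$ of these graphs have this property, which gives the second estimate.

By [CFGN, Theorem 1.1], a uniform connected planar graph on $j$ vertices has diameter at most $j^{2/7}$ outside an event of stretched exponential probability. Conditioned on their size, both objects have a polynomially bounded density with respect to such a graph. The diameter thus exceeds $t$ with probability at most $O((t^{7/2})^{-3/2})$ plus a superpolynomially small term. ∎

### 3.2 Decomposition of quadrangulations

Let $a_\bullet,a_\circ\in(0,1)$ satisfy
$$(1-a_\bullet)(1-a_\circ)=4a_\bullet a_\circ.\tag{3.3}$$
Define $p_\bullet,p_\circ,t_\bullet,t_\circ>0$ by
$$p_\bullet=a_\bullet(1-p_\bullet-2p_\circ),\qquad t_\bullet=p_\bullet(1-p_\bullet-2p_\circ),$$
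together with the same equations with the colours exchanged. We call $(t_\bullet,t_\circ)$ *critical weights*, and put
$$m(Q)=t_\bullet^{n_\bullet}t_\circ^{n_\circ}/|\operatorname{Aut}Q|.$$

A *piece* is a quadrangulated 4-gon with simple boundary in which the two sides running clockwise from white to black have no parallel inner edge. Let $Q$ have genus $g\ge1$ and $\operatorname{sys}(Q)\ge4g+6$. Emptying the maximal contractible 2-cycles and 4-cycles shows that $Q$ is obtained from a unique core $K$ by filling each face of $R(K)$ with a piece [CFGMN, §3]. The vertices of $R(K)$ are those that lie in no open disc bounded by a simple 4-cycle. Since $Q$ is bipartite, $R(K)$ is isometrically embedded in $Q$.

Let us compute the total weight $\Phi$ of pieces, counting inner vertices only. Tutte's enumeration of planar maps by vertices and faces [T] gives the weight of quadrangulated 2-gons, the single edge included:
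$$E=\frac{p_\bullet p_\circ(1-2p_\bullet-2p_\circ)}{t_\bullet t_\circ},\qquad\text{so that}\qquad t_\bullet E^2=a_\bullet(1-a_\circ)^2.$$
A piece is a simple quadrangulated 4-gon in which the inner edges and two of the sides are replaced by 2-gons. The enumeration of non-separable maps [BT] then gives
$$\Phi=E^2\,\frac{1-a_\bullet-a_\circ}{(1-a_\bullet)^2(1-a_\circ)^2}.$$

Now choose $a_\bullet=r/(1+r+s)$ and $a_\circ=s/(1+r+s)$. Then (3.3) follows from (3.1), and
$$t_\bullet\Phi=xy,\qquad t_\circ\Phi=y.$$
Let $Q(K)$ be obtained by filling $R(K)$ with independent Boltzmann pieces. By Euler's formula, for these weights,
$$\sum_{Q:\ \operatorname{sys}(Q)\ge4g+6}m(Q)\,\mathbf 1_{\{Q\in\cdot\}}=C\sum_Km(K)\,\mathbb P(Q(K)\in\cdot).\tag{3.4}$$

## 4. Scaling limit of bicoloured quadrangulations

In this section and the next, the critical weights are arbitrary.

### 4.1 Encoding by labelled maps

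A *labelled map* $U$ is a one-face map, rooted at a corner, with integer vertex labels $\ell$. Labels differ by at most 1 along edges, and the root has label 0 or 1. Vertices with even label are black and the others are white. The *size* of $U$ is its number of black vertices. Its *weight* is the product of $t_\bullet$ and $t_\circ$ over its vertices.

Add a vertex $v^*$ with label $\min\ell-1$. Join each corner to its *successor*, which is the next corner along the contour with a smaller label, or $v^*$ if there is none. Then erase the edges of $U$. This is a bijection onto quadrangulations of the same genus with a marked vertex and a marked edge [CMS]. For all vertices $u$ and corners $i,j$,
$$d(u,v^*)=\ell(u)-\ell(v^*),\qquad d(i,j)\le\ell(i)+\ell(j)-2\min_{[i,j]}\ell+2.\tag{4.1}$$

We let $Q_n$ be the image of a labelled map of genus $g$ and size $n$, drawn proportionally to its weight. Given $Q_n$ and the colour of $v^*$, the vertex $v^*$ is uniform among those of its colour, and the marked edge is uniform.

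For $g=0$, the normalized weights define the law $\mathbf P$ of a two-type Galton–Watson tree $T$. A black vertex has a geometric number of children, with parameter $p_\bullet+2p_\circ$. Each child is black with probability $p_\bullet/(p_\bullet+2p_\circ)$. White vertices behave symmetrically. Given the colours, the increments along bichromatic edges are independent uniform signs. We write $\mathbf P_n$ for this law conditioned on size $n$.

The black vertices form a Galton–Watson forest whose offspring law has exponential tails. Its mean is $a_\bullet+4a_\bullet a_\circ/(1-a_\circ)=1$. The Otter–Dwass formula and [ABDJ, Lemma 2.1] give $\mathbf P(\text{size}=n)\sim Cn^{-3/2}$ and
$$\mathbb P(M\text{ trees with black roots have total size }n)\le CMn^{-3/2}e^{-cM^2/n}.\tag{4.2}$$

Each black vertex has an i.i.d. number of white descendants reached through white vertices only. This number has exponential tails; let $\kappa$ be its mean. Chernoff's bound gives the following statement for $g=0$. It extends to all $g$ because, by Section 4.3, each tree yields only polynomially many maps.

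**(W)** *The total weight of the quadrangulations with $j$ vertices and $|n_\circ-\kappa n_\bullet|>j^{3/5}$ decays faster than any power of $j$.*

Let $(\mathbf e,Z)$ be the normalized Brownian excursion and the head of the Brownian snake it drives, both viewed on the circle $[0,1]/(0=1)$. Write $s\sim_{\mathbf e}t$ if $s$ and $t$ code the same point of the tree. Write $s\sim_Zt$ if $Z_s=Z_t$ is the minimum of $Z$ on one of the two intervals between them.

Let $D^*$ be the largest pseudo-distance that vanishes on $\sim_{\mathbf e}$ and is at most $Z_s+Z_t-2\min_{[s,t]}Z$ for both intervals. We use the following almost sure facts [LG07, LGP].

**(B)** *We have $D^*(s,t)=0$ if and only if $s\sim_{\mathbf e}t$ or $s\sim_Zt$. No time has a non-trivial class for both relations. Almost every time, and the unique time at which $Z$ is minimal, is alone in its class for both.*

Let $C_n,Z_n,D_n$ be the height, label and distance functions along the contour of $T$, with time rescaled to $[0,1]$. Heights are divided by a constant times $n^{1/2}$. Labels and distances are divided by $\lambda n^{1/4}$, for a constant $\lambda$.

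**Proposition 7.** *For a suitable choice of these constants, $(C_n,Z_n,D_n)\to(\mathbf e,Z,D^*)$ under $\mathbf P_n$. The first-visit times of the vertices of each colour are asymptotically uniform on $[0,1]$.*

*Proof.* The two-type tree is critical and irreducible, with exponential moments and centred bounded displacements. The convergence of $(C_n,Z_n)$ and the equidistribution of colours are therefore given by [M08, Theorems 2 and 4], after the usual passage from lexicographic to contour order.

For distances we use the re-rooting argument of [LG13, §8]. By (4.1), the sequence $D_n$ is tight and every subsequential limit satisfies $D\le D^*$. Let $S,S'$ be independent uniform times. Resampling $v^*$ within its colour shows that $D(S,S')$ has the law of $Z_S-\min Z$. This is also the law of $D^*(S,S')$ [LG13]. Hence $D=D^*$. ∎

### 4.2 Trees with marked vertices

Let $b(u,v)$ be the number of bichromatic edges between $u$ and $v$ in $T$.

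**Lemma 8.** *Under $\mathbf P_n$ the following hold.*

*(i) The expected number of pairs with $b(u,v)=k$ is at most $Cn(1+k)e^{-ck^2/n}$.*

*(ii) Fix a partition of $\{1,\dots,j\}$ into $j-r$ classes. The expected number of $j$-tuples of distinct vertices whose labels are constant on each class is $O(n^{j-r/4})$. If two of the vertices must also lie within tree distance $\delta\sqrt n$, the bound is multiplied by $O(\delta^{1/2})+o(1)$.*

*Proof.* The *frame* of a tuple is the subtree spanned by the tuple and the root. Cut it at the root, the marked vertices and the branch points. This leaves at most $2j-1$ segments, arranged in one of finitely many shapes. Fix the shape and the numbers $b_i$ of bichromatic edges on the segments, and put $b=\sum b_i$. We claim that the expected number of such tuples is at most
$$C(1+b)e^{-cb^2/n}.\tag{4.3}$$

Together with the trees hanging on its two sides, an inner black vertex of a segment has weight $t_\bullet/(1-p_\bullet-2p_\circ)^2=a_\bullet$. A black run thus has weight $a_\bullet/(1-a_\bullet)$, and similarly for white runs. Each bichromatic edge has two possible increments. By (3.3), the total weight of the marked trees with these data is bounded.

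Normalize this weight. The run lengths become independent geometric variables, and the corners of the frame carry independent geometric sequences of Galton–Watson trees. A black vertex of the frame, together with the trees in one of its corners, is itself a Galton–Watson tree. The size is therefore that of a forest with $M$ black roots, where $M\ge cb$ and $\mathbb EM\le C(1+b)$. The bound (4.2) gives the claim.

Summing (4.3) gives (i). For (ii), condition on the coloured tree. The increments along the segments are independent simple random walks with $b_i$ steps, subject to $r$ independent linear constraints. Some $r$ of these increments are then determined by the others. The constraints thus hold with probability at most $C\prod(1+b_i)^{-1/2}$, the product being over those $r$ segments. Multiply by (4.3) and sum over the $b_i$. Restricting one $b_i$ to be at most $\delta\sqrt n$ gives the extra factor. ∎

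### 4.3 From trees to maps of genus $g$

We use Chapuy's bijection [C11]. Every rooted one-face map of genus $g\ge1$ has $2g$ distinguished corners, called trisections. Such maps with a marked trisection are in bijection with the one-face maps of genus $g-j$ having $2j+1$ marked vertices, for $1\le j\le g$. The underlying graph is obtained by identifying the marked vertices. When $j=1$, the new contour is obtained by cutting the old one at one corner of each marked vertex and exchanging two intervals.

By iteration, the weight of labelled maps of genus $g$ is a sum, with positive coefficients, over labelled trees and sequences of identifications of vertices with equal labels. If the identifications form $i$ classes, they involve $2g+i$ vertices, and $i\le g$. By Lemma 8, such terms contribute $O(n^{-3/2+3g/2+i})$ at size $n$. When $i=g$, they consist of $g$ disjoint triples.

For an interval $I$, let $\varrho_I$ be the density of the occupation measure of $Z$ over $I$. Define a measure on $[0,1]^3$ by
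$$\Lambda(I_1\times I_2\times I_3)=\int\varrho_{I_1}\varrho_{I_2}\varrho_{I_3}.$$

**Proposition 9.** *The total weight of labelled maps of genus $g$ and size $n$ is asymptotic to $Cn^{5g/2-3/2}$. Up to $o(1)$ in total variation, $Q_n$ is obtained from a tree $T$ with $g$ marked triples. The law of $T$ is contiguous to a mixture of $\mathbf P_n,\dots,\mathbf P_{n+2g}$.*

*The functions $(C_n,Z_n,D_n)$ and the times of the marked vertices converge to $(\mathbf e,Z,D^*,\mathbf s)$, whose law is proportional to $\mathbb P(\mathrm d\mathbf e,\mathrm dZ)\,\Lambda^{\otimes g}(\mathrm d\mathbf s)$. The $3g$ times in $\mathbf s$ are distinct, and each is alone in its class for $D^*$.*

*Proof.* Work under $\mathbf P_n$. Fix a colour and an interval $I$. Let $X_a$ count the vertices of this colour with label $a$ that are first visited during $I$. Let $(S_k)$ be a simple random walk. Given the coloured tree,
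$$\mathbb E\sum_a(X_a-X_{a+2})^2=2\sum_{u,v}\big(\mathbb P(S_{b(u,v)}=0)-\mathbb P(S_{b(u,v)}=2)\big)\le C\sum_{u,v}(1+b(u,v))^{-3/2}.$$
By Lemma 8(i), the right side has expectation $O(n^{5/4})$.

Interpolate $n^{-3/4}X_a$ linearly between the points $a/(\lambda n^{1/4})$ with $a$ of the chosen parity. The resulting function has a tight support and a derivative bounded in $L^2$ in probability. It is therefore tight for the uniform norm. By Proposition 7, it converges uniformly to a constant times $\varrho_I$.

Now place mass $n^{-5/2}$ at the times of each triple of this colour with equal labels. The resulting measure converges to a constant times $\Lambda$, jointly with $(C_n,Z_n,D_n)$. By Lemma 8(ii), its total mass has bounded moments of all orders, and tuples with a repeated vertex are negligible.

Fix the colours of the $g$ triples. Gluing then changes the weight by a constant factor and the size by a constant. The first three assertions follow from uniform integrability, and the terms with $i<g$ are negligible.

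The limiting times are distinct by the last part of Lemma 8(ii), since close times correspond to close vertices in the tree. Their marginals are absolutely continuous, so (B) applies. ∎

In particular, all the corners of a marked vertex have asymptotically the same time.

### 4.4 Convergence of the distances

The marked times cut the circle into $3g$ arcs. The gluing reassembles these arcs into a new circle, in an order determined by the relative order of the times. Define $D_g^*$ as we defined $D^*$, but with intervals of the new circle, and require also that it vanish on each triple. This is a continuous pseudo-distance, and a function of $(\mathbf e,Z,\mathbf s)$.

**Proposition 10.** *Jointly with Proposition 9, the distances in $Q_n$ divided by $\lambda n^{1/4}$ converge uniformly to $D_g^*$.*

*Proof.* By (4.1), these distances are tight. We may assume that everything converges almost surely, and we call the limit $D_g$. Then $|Z_s-Z_t|\le D_g(s,t)\le D_g^*(s,t)$, and the quotient by $D_g$ is a compact geodesic space.

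Let $Q(T)$ be the planar quadrangulation coded by $T$. For an arc $A$, the *seam* $\Gamma_A$ consists of the first corner of $A$ and its iterated successors, as long as they stay in $A$. It is a geodesic in both $Q_n$ and $Q(T)$. Let $\Gamma$ be the union of the seams and $v^*$.

If the search for the successor of a corner leaves its arc, it ends in $\Gamma$, in either map. The two maps therefore have the same edges outside $\Gamma$, and the same distances to $\Gamma$.

In the limit, $\Gamma_A$ becomes the set of times in $A$ at which $Z$ equals its minimum since the start of $A$. On this set $D_g^*(s,t)=|Z_s-Z_t|$. Moreover $D^*(\cdot,\Gamma)=D_g(\cdot,\Gamma)$.

*Step 1: $D_g(s,t)=0$ implies $D_g^*(s,t)=0$.* Take a geodesic of $Q_n$, of length $o(n^{1/4})$, between corners converging to $s$ and $t$. Whenever it meets a seam, replace the part up to its last visit to that seam by a segment of the seam. The geodesic becomes a concatenation of boundedly many seam segments, single edges and paths avoiding $\Gamma$. After extracting a subsequence, it suffices to treat a path avoiding $\Gamma$.

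Such a path lies in $Q(T)$, so $D^*(s,t)=0$. By (B), the conclusion is immediate unless $s\ne t$ and $s\sim_Zt$ through an interval that contains a marked time $\sigma$. This interval does not contain the time $\sigma^*$ at which $Z$ is minimal. Hence $\sigma$ and $\sigma^*$ separate $s$ from $t$.

An edge avoiding $\Gamma$ joins two corners on the same side of the discrete versions of $\sigma$ and $\sigma^*$. The path must therefore visit a vertex with corners on both sides. In the limit we obtain times $u\sim_{\mathbf e}u'$, one on each closed side, with $D^*(s,u)=0$.

If $u=u'$, then $u\in\{\sigma,\sigma^*\}$, and these two times are alone in their classes. If $u\ne u'$, then some time has a non-trivial class for both relations. Both cases are impossible.

*Step 2: if $2D_g(s,t)<D_g(s,\Gamma)$, then $D_g^*(s,t)=D_g(s,t)$.* Discrete geodesics between corners converging to $s$ and $t$ avoid $\Gamma$, so $D^*(s,t)\le D_g(s,t)$. Take a nearly optimal chain from $s$ to $t$ for $D^*$. It alternates identifications in the tree with steps through intervals $[u,u']$.

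Suppose that one of these intervals contains a marked time, and let $z=\min_{[u,u']}Z$. The first time from $u'$ onwards at which $Z=z$ belongs to $\Gamma$. Thus $D^*(u',\Gamma)\le Z_{u'}-z$, and $D^*(s,\Gamma)$ is at most twice the length of the chain. This contradicts the assumption. So all the intervals are intervals of the new circle, and $D_g^*(s,t)\le D^*(s,t)$.

*Step 3.* By Step 1 and compactness, $D_g^*$ is continuous on the quotient by $D_g$. Follow a geodesic of this quotient. Whenever it meets a seam, jump to its last visit to that seam. On each jump, $D_g^*=|Z_s-Z_t|\le D_g$. What remains is a finite number of open arcs disjoint from $\Gamma$. On each of them $D_g^*\le D_g$, by Step 2 and continuity. The triangle inequality gives $D_g^*\le D_g$. ∎

### 4.5 Smoothing the size, and proof of Theorem 3

Let $\psi\ge0$ be continuous, compactly supported and non-zero. The *smoothed law* $\mathbf Q_{N,\psi}$ on quadrangulations of genus $g$ is proportional to
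$$m(Q)\,\psi\big((n_\bullet-N)/N^{2/3}\big).$$
By (W), marking a vertex and an edge multiplies the weight by $(C+o(1))N^2$, outside a negligible set. Proposition 9 then gives
$$\sum_Qm(Q)\,\psi\big((n_\bullet-N)/N^{2/3}\big)\sim C\,N^{\tau+2/3}\int\psi.\tag{4.4}$$
It also shows that $\mathbf Q_{N,\psi}$ is within $o(1)$ in total variation of a mixture of the laws of $Q_n$ with $n\sim N$.

*Proof of Theorem 3.* Propositions 7 and 10 give GHP convergence to the quotient of $[0,1]$ by $D_g^*$. All three measures converge to the image of Lebesgue measure. The law of this limit does not depend on the weights.

To identify it, take $t_\bullet=t_\circ$, so that $\kappa=1$. By (W), replacing $n_\bullet$ by $(n_\bullet+n_\circ)/2$ changes $\mathbf Q_{N,\psi}$ by $o(1)$. The result is asymptotically a mixture of uniform rooted quadrangulations with about $2N$ faces. By [BM], the limit is a multiple of $\mathbf S_g$, and none of the constants involved depends on $g$. ∎

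## 5. Modification of distances in quadrangulations

Fix $L\ge1$ and a law $\nu$ on $[1,L]$. Give independent weights $\omega_{uv}$ of law $\nu$ to the pairs of black vertices. Two black vertices are *linked* if they have two distinct common neighbours. When $g\ge1$, the pair is *blocked* if one vertex lies on a contractible simple 4-cycle and the other lies in the open disc that it bounds.

We consider paths with two kinds of steps:

- a *slow* step follows an edge, and costs $L$ times the degree of its white end;
- a *fast* step joins a linked pair $u,v$ that is not blocked, and costs $\omega_{uv}$.

Let $d_\omega$ be the resulting distance, and let $d_0$ be the distance that uses slow steps only. Then $d/2\le d_\omega\le d_0$.

**Proposition 11.** *There is $c_\nu>0$ such that, for every $g\ge1$, we have $n^{-1/4}\max|d_\omega-c_\nu d|\to0$ in probability on $Q_n$.*

We first work in the plane, with a variant $d_*$ of $d_\omega$. In the definition of a blocked pair, replace the disc by the side of the cycle that does not contain $v^*$, and ignore cycles through $v^*$.

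A vertex of smallest label on the cycle has a neighbour of smaller label, which lies on the side of $v^*$. Whether $\{u,v\}$ is blocked for $d_*$ can thus be read from the embedded balls of radius 4 around $u$ and $v$, with their labels up to translation. This local rule also makes sense in the half-plane defined below.

### 5.1 Lines, bands and the half-plane

Let $T$ have law $\mathbf P$, and let $k\le-2$ be even. The *line* $\mathcal L_k$ is the sequence, in contour order, of the vertices of label $k$ that have no ancestor of label $k$. Let $\mathcal F_k$ be generated by the tree without the strict descendants of $\mathcal L_k$, together with the weights between its vertices. Given $\mathcal F_k$, the subtrees rooted on $\mathcal L_k$ are i.i.d. Galton–Watson trees with black roots.

The successor of a corner in one of these subtrees is again in one of them, or is $v^*$. The successor of any other corner is outside the subtrees, or is the first corner of a vertex of $\mathcal L_k$. Hence a non-empty line separates the root from $v^*$. The part of the quadrangulation below the line is a function of the cyclic sequence of subtrees.

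For $h$ even, the part between $\mathcal L_k$ and $\mathcal L_{k-h}$ is a *band*. A *crossing* is a path in the band from the top line to the bottom line that takes no fast step within distance 4 of these lines. The lines are black, so every white vertex of the band has all its edges in the band. The crossings and their costs are therefore $\mathcal F_{k-h}$-measurable.

The *descent* from $x\in\mathcal L_k$ is the path of slow steps through the iterated successors of the first corner of $x$. Every second vertex of a descent lies on a line.

**Lemma 12.** *(i) Given $\mathcal F_k$ and $x\in\mathcal L_k$, the degree of the first white vertex of the descent from $x$ has an exponential tail, uniformly.*

*(ii) There is $C_0$ such that, under $\mathbf P_n$ and with very high probability:*

- *all degrees are at most $\log^5n$;*
- *for all $j$, the first $j$ steps of any descent cost at most $C_0(j+n^{1/8})$;*
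- *$d_0\le C_0(d+n^{1/8})$ for all pairs of vertices.*

*Proof.* Explore trees along the contour, in either direction. Each visit to a corner of label $j$ is followed by a new child of label $j-1$ with conditional probability bounded below. So the number of corners of label $j$ seen before the next corner of label $j-1$ is dominated by a geometric variable.

Let $f$ be the white vertex in (i). The corners whose successor is the first corner of $f$ are found by one forward and one backward exploration from $x$. The subtree of $f$ is a fresh Galton–Watson tree. Each of the geometrically many children of $f$ contributes one more edge, and the corners found by one backward exploration. This proves (i). A union bound over corners gives the bound on degrees.

By (i), the costs of successive pairs of steps along a descent are adapted to $(\mathcal F_k)$ and have bounded conditional exponential moments. Chernoff's bound gives the second assertion under $\mathbf P$, with stretched exponential probability. This survives a polynomial union bound and the conditioning on the size.

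In particular, the last inequality holds between the root and $v^*$. Any ordered pair of vertices plays these two roles for some choice of the marked edge and vertex. Such a choice changes the size by at most 1 and the weight by a bounded factor. A union bound concludes. ∎

The *half-plane* is built by the successor rule from a bi-infinite i.i.d. sequence of trees whose black roots have label 0. These roots form the line $\mathcal L_0$. Let $\Theta_h$ be the least cost of a crossing from a given root to $\mathcal L_{-h}$.

**Lemma 13.** *There is $c_\nu\in[1/2,\infty)$ such that $\Theta_h/h\to c_\nu$ in $L^1$.*

*Proof.* The descent shows that $\mathbb E\Theta_h<\infty$. Seen from the end of an optimal crossing, the trees below $\mathcal L_{-h}$ form an independent half-plane. Hence $\Theta_{h+h'}$ is at most $\Theta_h$ plus an independent copy of $\Theta_{h'}$.

It follows that $\mathbb E\Theta_h/h$ converges to its infimum $c_\nu\ge1/2$. The law of large numbers for successive bands gives $\mathbb E(\Theta_h/h-c_\nu)^+\to0$. Together these two facts give convergence in $L^1$. ∎

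### 5.2 The planar case

**Proposition 14.** *Under $\mathbf P_n$, we have $n^{-1/4}\max_u|d_*(u,v^*)-c_\nu d(u,v^*)|\to0$ in probability.*

*Proof.* It suffices to treat the root. Indeed, the law is invariant under uniform re-rooting, finitely many uniform corners are nearly dense, and Lemma 12(ii) controls $d_*\le d_0$ at short distances. Fix a small $\varepsilon>0$.

*Upper bound.* Choose $h$ with $\mathbb E\Theta_h\le(c_\nu+\varepsilon)h$. Work under $\mathbf P$. Descend to $\mathcal L_{-2}$, and then take optimal crossings of successive bands of height $h$, as long as the bottom line is non-empty. The cost of each crossing is bounded by that of a descent, so it has a bounded conditional exponential moment.

In the half-plane, an optimal crossing and its neighbourhood involve only finitely many trees. Hence there is $M$ such that, whenever the top line has at least $M$ vertices, the conditional mean cost is at most $(c_\nu+2\varepsilon)h$. A line with fewer than $M$ vertices is the last one with probability bounded below. The number of such lines thus has a geometric tail.

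By Chernoff's bound, outside an event of stretched exponential probability, the first $j$ crossings cost at most $(c_\nu+3\varepsilon)jh+n^{1/8}$ for all $j$. This remains true under $\mathbf P_n$. The first and last $O(h)$ steps have polylogarithmic cost, which proves the upper bound.

*Lower bound.* Fix $\theta>0$. By Proposition 7 and Lemma 5(i), there is $\theta'>0$ such that the following holds with probability arbitrarily close to 1. Every line whose level is at least $\theta n^{1/4}$ away from both $0$ and $\ell(v^*)$ has diameter at least $\theta'n^{1/4}$.

Take $h=2\lfloor\eta n^{1/4}\rfloor$, where $\eta$ is small compared with $\theta$ and with $\theta'/(1+c_\nu)$. Consider the bands between consecutive multiples of $h$ in this range of levels. Their number is tight. We show that all crossings of one such band, with top line $\mathcal L_k$, cost at least $(c_\nu-C\varepsilon)h$, with probability arbitrarily close to 1.

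*(a) Reduction to finitely many starting points.* Mark $M$ equally spaced *grid points* on $\mathcal L_k$, or all its vertices if there are fewer. Call a subtree *deep* if it reaches a label at most $k-\varepsilon h$.

By Proposition 7, the number of deep subtrees is tight. Under $\mathbf P_n$, the subtrees are exchangeable given $\mathcal F_k$. For $M$ large, with probability close to 1, there is therefore at most one deep subtree between consecutive grid points.

On this event, the descent from any vertex of $\mathcal L_k$ merges within $\varepsilon h+1$ steps with the descent from a neighbouring grid point. By Lemma 12(ii), any crossing can be made to start at a grid point, at an extra cost of at most $C\varepsilon h$.

*(b) Comparison with the half-plane.* Suppose that a crossing from a grid point costs at most $(c_\nu-\varepsilon)h$. It stays within distance $2c_\nu h$ of its start. The line has diameter at least $\theta'n^{1/4}$, and each of its vertices is within distance $3h$ of a grid point. So the crossing stays at distance more than 10 from the part, within the band, of the descent from some other grid point.

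Let $\mathcal B$ be the event that there are two such grid points and such a crossing. It is $\mathcal F_{k-h}$-measurable. Cut the cyclic sequence of subtrees just before the second grid point, and extend it to a bi-infinite i.i.d. sequence. In the band, all the edges removed by the cut end on that descent. The crossing is thus a crossing of the half-plane, with the same cost. By Lemma 13,
$$\mathbf P(\mathcal B\mid\mathcal F_k)\le M^2\,\mathbb P\big(\Theta_h\le(c_\nu-\varepsilon)h\big)\to0.$$

*(c) Conditioning on the size.* By Proposition 7, for $\delta$ small and with $\mathbf P_n$-probability close to 1, there are at least $\delta n$ black vertices above $\mathcal L_k$ and at least $\delta n$ below $\mathcal L_{k-h}$.

The first of these events is $\mathcal F_k$-measurable and has $\mathbf P$-probability $O(n^{-1/2})$. Given $\mathcal F_{k-h}$, the lower forest has any prescribed size larger than $\delta n$ with probability $O(1/n)$, by (4.2). The $\mathbf P_n$-probability that both events and $\mathcal B$ occur is therefore at most
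$$Cn^{3/2}\cdot O(n^{-1/2})\cdot o(1)\cdot O(n^{-1})=o(1).$$
This proves the claim about crossings.

Finally, take any path from the root to $v^*$. For each band, consider its first visit within distance 6 of the bottom line, and its last earlier visit within distance 6 of the top line. The subpaths between these visits are disjoint, and each extends to a crossing at polylogarithmic cost. Sum over the bands, and let $\theta$ and $\varepsilon$ tend to 0. ∎

### 5.3 Proof of Proposition 11

We first show that a macroscopic ball around $v^*$ looks planar. By Theorem 3 and Lemma 5, we have $\operatorname{sys}(Q_n)\ge sn^{1/4}$ with probability close to 1 when $s$ is small.

Let $H$ be the image in $U$ of the subtree of $T$ spanned by the marked vertices. It has minimum degree at least 2, and $U$ is obtained from it by attaching trees.

Let $w\in H$, and follow successors from the two corners of $w$ on either side of an edge of $H$. This gives a closed walk of length $2d(w,v^*)$. It is homotopic to a simple curve that crosses $U$ only once, through that edge. If this curve bounded a disc, the disc would contain a cycle of $H$, which is impossible in a one-face map. Hence
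$$\ell(w)\ge\ell(v^*)+\operatorname{sys}(Q_n)/2\qquad\text{for all }w\in H.$$

Given $(Q_n,v^*)$, the root corner is uniform. By the equicontinuity of labels, there is $\delta>0$ such that, with conditional probability at least $\delta$, the path from the root to $H$ has all its labels above $\ell(v^*)+sn^{1/4}/4$. To show that a property of $(Q_n,v^*)$ holds a.a.s., we may therefore restrict to this event.

Let $k$ be the largest even level, at most $-2$, that is smaller than all labels on the frame of the marked vertices. The gluing only changes the cyclic order of the subtrees rooted on $\mathcal L_k$. It does so by a permutation determined by the part of $T$ above the line.

Apply this permutation to the subtrees, and call the new tree $\widetilde T$. This operation is a weight-preserving bijection, so $\widetilde T$ has the same law as $T$. Below $\mathcal L_k$, the map $Q_n$ coincides with the planar map $Q(\widetilde T)$. By contiguity, Lemma 12 and Proposition 14 apply to $Q(\widetilde T)$.

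Geodesics for $d$, $d_0$ and $d_*$ between vertices close to $v^*$ stay below $\mathcal L_k$. So there is $r=r(s)>0$ such that, a.a.s. on the event $\operatorname{sys}(Q_n)\ge sn^{1/4}$, all $u,v$ within distance $rn^{1/4}$ of $v^*$ satisfy
$$d_0(u,v)\le C_0(d(u,v)+n^{1/8}),\qquad|d_*(u,v^*)-c_\nu d(u,v^*)|=o(n^{1/4}).\tag{5.1}$$

By Lemma 5(ii), the steps allowed for $d_*$ and for $d_\omega$ differ only in a ball of radius $o(n^{1/4})$ around $v^*$. Between its first and last visits to that ball, a path can be replaced by slow steps at cost $o(n^{1/4})$. Hence (5.1) also holds with $d_\omega$ in place of $d_*$.

The distance $d_\omega$ does not depend on $v^*$. Thus (5.1) holds simultaneously for any fixed number of independent resamplings of $v^*$. With probability close to 1, sufficiently many of them are $\varepsilon n^{1/4}$-dense. This gives $|d_\omega-c_\nu d|\le C\varepsilon n^{1/4}$ for all pairs at distance at most $rn^{1/4}/2$.

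A geodesic for $d$ or for $d_\omega$ splits into a tight number of such portions, and this number does not depend on $\varepsilon$. Letting $\varepsilon\to0$ completes the proof. ∎

## 6. Scaling limit of the 3-connected core

We now fix the weights of Section 3.2, and write $v,e$ for $v(K),e(K)$. Every core satisfies $e/3-O(1)\le v\le 2e/3$.

### 6.1 The size of the core

Let $\zeta_\bullet,\zeta_\circ$ be the numbers of inner black and white vertices of a Boltzmann piece. A piece is a rooted planar quadrangulation, so $\mathbb P(\zeta_\bullet=j)=O(j^{-5/2})$ by (4.2). By (W), the variable $\zeta_\circ$ has tail $O(t^{-3/2})$ and $\zeta_\circ-\kappa\zeta_\bullet$ has tail $O(t^{-5/2})$. In particular the latter has finite variance.

Define $\alpha,\beta,\beta'$ by
$$(1+\kappa)\alpha=1+\mathbb E[\zeta_\circ-\kappa\zeta_\bullet],\qquad\beta=\alpha+\mathbb E\zeta_\bullet,\qquad\beta'=\alpha\,\mathbb E\xi+\mathbb E\eta.$$
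A core is *regular* if $|v-\alpha e|\le e^{5/8}$. In that case, up to $O(e^{5/8})$, the map $Q(K)$ has on average $\beta e$ black vertices and $G(K)$ has on average $\beta'e$ vertices.

In what follows $k\to\infty$, and we put $z(K)=(e-k)/k^{2/3}$. For graphs we take $k=\lfloor n/\beta'\rfloor$.

**Lemma 15.** *(i) The $m$-weight of the irregular cores with $k$ edges decays faster than any power of $k$.*

*(ii) The regular cores with $0\le z(K)\le1$ have $m$-weight $O(k^{\tau+2/3})$.*

*(iii) Both under $\mathbf Q_{\beta k,\psi}$ and for $G_n$, the core exists and is regular a.a.s., and $z(K)$ is tight.*

*Proof.* In $Q(K)$, Euler's formula shows that $n_\circ-\kappa n_\bullet$ equals $(1+\kappa)(\alpha e-v)+O(1)$ plus a centred sum of variance $O(e)$. If $K$ is irregular and large, then $Q(K)$ belongs to the set described in (W) with probability at least $1/2$. With (3.4), this gives (i).

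A centred sum of $O(e)$ independent variables with tails $O(t^{-3/2})$ exceeds $t$ in absolute value with probability $O(et^{-3/2})$. For $K$ as in (ii), we thus have $|n_\bullet-\beta k|\le Ck^{2/3}$ with probability at least $1/2$. Then (ii) follows from (3.4) and (4.4).

For (iii), existence follows from Lemma 5 for quadrangulations and from Section 3.1 for graphs. Let $K$ be regular with $|z(K)|\ge A$, where $A$ is large. The same tail bound gives
$$\mathbb E\,\psi\Big(\frac{n_\bullet(Q(K))-\beta k}{(\beta k)^{2/3}}\Big)\le\frac{Ce}{|e-k|^{3/2}}.$$
For graphs, split the substituted objects into two groups, each containing half of the rooted graphs attached at vertices. If $G(K)$ has $n$ vertices, one group deviates from its mean by at least $c|e-k|$. By Gnedenko's local limit theorem, the other group has any given size with probability $O(e^{-2/3})$. Hence
$$\mathbb P(|V(G(K))|=n)\le\frac{Ce^{1/3}}{|e-k|^{3/2}}.$$

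Both quantities vanish when $e>Ck$. Sum them using (ii), and divide by the total weights, which have order $k^{\tau+2/3}$ and $k^\tau$ respectively. In both models, the range $e\ge k/2$ contributes $O(A^{-1/2})$. The range $e<k/2$ contributes $O(k^{-1/6})$, because $\tau\ge-1$.

Irregular cores with $e\le ck$ contribute $O(k^{-3/2})$ before normalization, by (i) and the tail bound. The other irregular cores are negligible by (i). ∎

### 6.2 The core of a quadrangulation

Let $\mu_V$ be the uniform measure on $V(K)$. Let $\mu_E$ be the law of a uniform end of a uniform edge. Put
$$\mathbf X(K)=(V(K),e^{-1/4}d_R,\mu_E).$$
Let $d_\nu$ be the first-passage distance on $K$ with i.i.d. edge lengths of law $\nu$.

**Lemma 16.** *Let $K$ be the core under $\mathbf Q_{\beta k,\psi}$.*

*(i) The space $\mathbf X(K)$ converges to a multiple $\mathbf X_\infty$ of $\mathbf S_g$, and $\|\mu_V-\mu_E\|\to0$ in probability.*

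*(ii) If $\nu$ is a law on $[1,\infty)$ with tail $O(t^{-5})$, there is $c_\nu>0$ such that $e^{-1/4}\max|d_\nu-c_\nu d_R|\to0$ in probability.*

*The constants do not depend on $g$ or $\psi$.*

*Proof.* (i) By Lemma 5(ii), all pieces have diameter $o(k^{1/4})$. So $V(K)$ is asymptotically dense in $Q$, and its covering numbers are tight.

By (3.4), (4.4) and Lemma 15, an event is negligible if its probability for $Q(K)$ tends to 0 uniformly in $K$. We may therefore apply (2.1) to the pieces. Counting their faces shows that the face measure of $Q$ is close to $\mu_E$. Counting their black vertices shows that the counting measure on black vertices is
$$v\mu_V+e\,\mathbb E[\zeta_\bullet]\,\mu_E+o(k).$$
Both assertions now follow from Theorem 3.

(ii) Suppose first that $\nu$ is supported on $[1,L]$. We claim that $d_\nu=d_\omega$ on $V(K)$, where the edge $uv$ has length $\omega_{uv}$.

Two faces of $K$ share at most one edge, and every 4-cycle of $R(K)$ bounds a face. Hence two linked vertices always lie in a common piece. If one of them is in $V(K)$ and the other is not, the boundary of that piece blocks the pair. The fast steps from a vertex of $K$ are thus exactly its edges in $K$, and $d_\omega\le d_\nu$.

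Conversely, consider a portion of a path between consecutive visits $u,u'$ to $V(K)$ that is not a single fast step. It starts with a slow step, so it costs at least $L$. If it visits no white vertex of $R(K)$, then $u$ and $u'$ are equal or adjacent in $K$.

Otherwise, the white vertices of $R(K)$ that it visits form a chain of adjacent faces of $K$, leading from $u$ to $u'$. The portion pays at least $L$ times the degree of each of these faces, which is enough to walk along their boundaries. This proves the claim, and Proposition 11 gives (ii) for bounded lengths.

For general $\nu$ we truncate, as in [AFL]. Let $d_L$ be the distance for the lengths $\min(\omega,L)$, and let $c_L$ be its constant. Then $c_L$ is non-decreasing. The law of large numbers along a graph geodesic of $K$ shows that it is bounded. Let $c_\nu$ be its limit.

There are arbitrarily large $L$ with $\mathbb E[\omega-L\mid\omega\ge L]\le L$. Otherwise $L\,\mathbb E(\omega-L)^+$ would be eventually non-decreasing, contradicting the tail bound. Fix such an $L$.

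For each pair of vertices, choose a $d_L$-geodesic as a function of the truncated lengths. It has at most $2(d_L-d_{L/2})/L$ edges with $\omega\ge L$. Given the truncated lengths, the excesses of these edges are independent with mean at most $L$.

A.a.s. no length exceeds $k^{2/9}$. Apply Chernoff's bound to the excesses truncated at $k^{2/9}$, and take a union bound over pairs. This gives, uniformly,
$$d_L\le d_\nu\le d_L+4(d_L-d_{L/2})+o(k^{1/4}).$$
Since $c_L-c_{L/2}\to0$, the result follows. ∎

### 6.3 Transfer to the core of the random graph

The centred sum of $k$ copies of $\eta$, divided by $k^{2/3}$, is tight. The sum of $v$ copies of $\xi$ obeys Gnedenko's local limit theorem, with a stable density of index $3/2$. This density is continuous and positive.

Every subsequence therefore has a further subsequence along which
$$k^{2/3}\,\mathbb P(|V(G(K))|=n)=h(z(K))+o(1),\tag{6.1}$$
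uniformly over regular cores with $z(K)$ bounded. Here $h$ is a continuous positive function.

**Lemma 17.** *Let $\varphi$ be a bounded function of cores, invariant under reflection. If $\mathbb E\varphi(K)\to0$ under $\mathbf Q_{\beta k,\psi}$ for every $\psi$, then $\mathbb E\varphi(K_n)\to0$.*

*Proof.* Consider the signed measures
$$\sigma_k=k^{-\tau-2/3}\sum_Km(K)\varphi(K)\,\delta_{z(K)},$$
where the sum is over regular cores with $k/2\le e\le2k$. By Lemma 15(ii), their total variation on unit intervals is uniformly bounded.

Pass to a subsequence along which three things hold: (6.1) is valid; $\sigma_k$ converges vaguely to some $\sigma$; and the centred sum of $k$ copies of $\zeta_\bullet$, divided by $k^{2/3}$, converges in law to some $Y$. The variable $Y$ is infinitely divisible, so its characteristic function never vanishes.

For a regular core with $z(K)\to z$, the variable $(n_\bullet(Q(K))-\beta k)/k^{2/3}$ converges in law to $\beta z+Y$. By (3.4), the tail estimates in Lemma 15 and the hypothesis,
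$$\int\sigma(\mathrm dz)\,\mathbb E\,\psi(\beta z+Y)=0$$
for all continuous compactly supported $\psi$. In other words, the convolution of $\sigma$ with the law of $Y/\beta$ is zero.

Convolve each of these two measures with a Gaussian density. The first becomes a bounded continuous function. The second becomes an integrable function whose Fourier transform has no zero. By Wiener's Tauberian theorem [Ru, Ch. 9], the first function vanishes. Hence $\sigma=0$.

By (3.2) and (6.1), the contribution to $\mathbb E\varphi(K_n)$ of any bounded range of $z(K)$, cut off continuously, therefore tends to 0. Lemma 15(iii) concludes. ∎

We apply Lemma 17 to three kinds of functions:

- $F(\mathbf X(K))-\mathbb EF(\mathbf X_\infty)$, for $F$ bounded and continuous;
- $\min(1,\|\mu_V-\mu_E\|)$;
- the probability, given $K$, that $\max|d_\nu-c_\nu d_R|>\varepsilon e^{1/4}$.

It follows that **Lemma 16 also holds for $K_n$**, with edge lengths that are i.i.d. given $K_n$.

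## 7. Gromov–Hausdorff–Prokhorov distance between a random graph and its core

In $G_n$, the substituted objects are not independent, because their total size is fixed. The graphs attached at vertices absorb this conditioning.

Let $K$ be regular with $z(K)$ bounded. Let $\mathcal A$ be an event for $G(K)$ that is independent of half of the rooted graphs attached at vertices. This half has any given size with probability $O(k^{-2/3})$. By (6.1), the conditioning event has probability at least $ck^{-2/3}$. Hence
$$\mathbb P\big(\mathcal A\ \big|\ |V(G(K))|=n\big)\le C\,\mathbb P(\mathcal A).\tag{7.1}$$

*Proof of Theorems 1 and 4.* Let $\nu$ be the law of the distance between the poles of a Boltzmann network. By Lemma 6, it has tail $O(t^{-5})$. In $G(K)$, the graph distance restricted to $V(K)$ is $d_\nu$, and it depends only on the networks. By (7.1) and Section 6.3,
$$n^{-1/4}\max_{V(K_n)^2}|d_{\rm gr}-c_\nu d_R|\to0\quad\text{in probability.}$$

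Next, apply (7.1) separately to the networks and to each half of the rooted graphs. By Lemma 6, they all have diameter at most $n^{2/9}$, outside an event of probability $O(n^{-1/9})$. So every vertex of $G_n$ is within distance $o(n^{1/4})$ of $V(K_n)$.

Move each vertex of $G_n$ to the vertex of $K_n$ that carries its rooted graph, or spread it equally on the two ends of the edge that carries its network. By (2.1) and (7.1), applied to the same three groups, the image of the counting measure is
$$v\,\mathbb E[\xi]\,\mu_V+e\,\mathbb E[\eta]\,\mu_E+o(n).$$
Since $\|\mu_V-\mu_E\|\to0$, the image of $\mu_{G_n}$ is close to both $\mu_V$ and $\mu_E$.

Finally, $e(K_n)/n\to1/\beta'$ by Lemma 15, and $\mathbf X(K_n)$ converges to a multiple of $\mathbf S_g$. Choose $c_2$ so that the third space in Theorem 4 converges to $\mathbf S_g$, and put $c_1=2c_2c_\nu$. The GHP distances between the three spaces then tend to 0 in probability. Neither constant depends on $g$. ∎

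*Proof of Theorem 2.* A.a.s. the face-width of $G_n$ equals $\operatorname{sys}(R(K_n))/2$. By Theorem 4, the quadrangulation $R(K_n)$, with distances divided by $2c_2n^{1/4}$, converges to $\mathbf S_g$ jointly with $G_n$. Lemma 5(ii) gives the result. ∎
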